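\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\B}{\mathfrak B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}

\title[Direct and inverse theorems]{Direct and inverse theorems for the Bergman kernel expansion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the remainder of the Bergman kernel expansion from above and from below by the derivatives of the metrics, with constants independent of the order. It follows that real analytic, Gevrey, Denjoy--Carleman and H\"older metrics are each characterized by the size of the remainder. Off the diagonal there is no such characterization of analyticity: we give a counterexample to a conjecture of Zelditch.
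\end{abstract}

\maketitle \tableofcontents

\section{Introduction}

Let $M$ be a compact complex manifold of dimension $n$, polarized by a positive Hermitian line bundle $(L,h_L)$, and let $(E,h_E)$ be a holomorphic Hermitian vector bundle over $M$. We use the K\"ahler form $\omega=c_1(L,h_L)$ and the volume form $dV=\omega^n/n!$. The Bergman kernel $\B_m(x,y)$ is the kernel of the orthogonal projection onto $H^0(M,L^m\otimes E)$. We write $\B_m(x)\in\mathrm{End}(E_x)$ for its restriction to the diagonal.

Tian~\cite{tian} found the leading behavior of $\B_m(x)$ by means of peak sections. The full expansion is due to Catlin~\cite{cat} and Zelditch~\cite{zel}.

\begin{theorem}[Catlin, Zelditch]\label{thm:CZ}
If the metrics are smooth, there are smooth sections $a_0=I,a_1,\dots$ of $\mathrm{End}(E)$ such that the remainder
\[
R_N(m)=m^{-n}\B_m-\sum_{j<N}a_jm^{-j}
\]
satisfies $\|R_N(m)\|_{\mathcal C^\mu}\le C_{N,\mu}m^{-N}$ for all $N,\mu\ge0$.
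\end{theorem}

See~\cite{lu} for the first coefficients and~\cite{bbs,dlm} for other proofs. This paper is about the constants $C_{N,\mu}$.

Liu and Lu~\cite{liulu} let $N$ tend to infinity with $m$, at an unspecified rate for smooth metrics. For real analytic metrics they stated the error bound $e^{-\eps(\log m)^3}$. Hezari, Lu and Xu~\cite{hlx} obtained $e^{-c\sqrt m}$. Rouby, Sj\"ostrand and V\~u Ng\d{o}c~\cite{rsv} and Deleporte~\cite{del} then reached $e^{-cm}$, with $|a_j|\le C^{j+1}j!$; see also~\cite{charles,dhs,hx2}. For Gevrey metrics of order $s$, Xiong and Xu~\cite{xx}, improving on~\cite{xu}, proved $|a_j|\le C^{j+1}j!^{2s-1}$ with error $\exp(-cm^{1/(2s-1)})$. They also showed by example that the exponent cannot be lowered for the class as a whole. Results for metrics of low regularity can be found in~\cite{bd,zhou}.

We prove one estimate that holds for every smooth metric, and we show that every metric essentially attains it.

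Fix finitely many coordinate systems, each defined near $\{|z|\le2\}$, where $|z|=\max|z_k|$, together with holomorphic frames of $L$ and $E$. We require the sets $\{|z|<1/2\}$ to cover $M$, and we call the sets $U=\{|z|<1\}$ the \emph{charts}. In the frames, $h_L=e^{-\phi}$ and $h_E$ is a matrix $H$. Choose $\Lambda$ so that, on each $\{|z|\le2\}$,
\[
\|\phi\|_{\mathcal C^2}\le\Lambda,\qquad (\phi_{k\bar l})\ge\Lambda^{-1}I,\qquad \Lambda^{-1}I\le H\le\Lambda I.
\]
A constant is \emph{uniform} if it depends only on this atlas and on $\Lambda$. For $\alpha\in\mathbb N^{2n}$, let $\pa^\alpha$ be the corresponding derivative in $(z,\bar z)$. Define $\rho_k$ to be the largest $\rho\in(0,1]$ such that, on every chart and for $1\le j\le k$,
\[
|\pa^\alpha\phi|\le\alpha!\,\rho^{-j}\quad(|\alpha|=j+2),\qquad
|\pa^\alpha H|\le\alpha!\,\rho^{-j}\quad(|\alpha|=j).
\]
Thus $\rho_k$ is the radius of analyticity of the metrics as seen by $k$ derivatives of $\omega$ and $h_E$.

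\begin{theorem}\label{thm:direct}
Let the metrics be smooth. There is a uniform constant $C$ such that, for all $m\ge1$, $N\ge0$ and $\alpha$, on every chart,
\[
|\pa^\alpha R_N(m)|\le C^{k+1}\,\alpha!\,N!\,\rho_k^{-k}\,m^{-N},\qquad k=2N+|\alpha|.
\]
\end{theorem}

In particular $|R_N(m)|\le Ce^{-N}$ whenever $CN\le m\rho_{2N}^2$, for a uniform $C$. This gives an explicit rate in~\cite[Theorem 1.2]{liulu}. It also contains the analytic and Gevrey bounds on the diagonal quoted above.

Our main result is the converse. Let $\tau_N$ be the largest $\tau\in(0,1]$ such that
\[
\sup_M|R_j(m)|\le\frac{j!}{(m\tau^2)^{j}}\qquad\text{for all }1\le j\le N,\ m\ge1,
\]
where $|\cdot|$ is the operator norm of $h_E$. No derivative of the remainder enters this definition.

\begin{theorem}\label{thm:main}
Let the metrics be smooth. There is a uniform constant $C$ such that
\[
C^{-1}\rho_{2N}\le\tau_N\le C\rho_{2N-1}\qquad\text{for all }N\ge1.
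\]
\end{theorem}

Let $\cM_k\ge1$ be a sequence such that $\cM_k^{1/k}$ is nondecreasing and $\cM_{k+1}\le B^{k+1}\cM_k$ for some $B$. The metrics are \emph{of class $\cM$} if $|\pa^\alpha\phi|+|\pa^\alpha H|\le B^{|\alpha|+1}\alpha!\,\cM_{|\alpha|}$ on every chart, for some $B$. Quasianalytic classes are allowed.

\begin{cor}\label{cor:DC}
Smooth metrics are of class $\cM$ if and only if, for some $B$,
\[
\sup_M|R_N(m)|\le B^{N+1}N!\,\cM_{2N}\,m^{-N}\qquad\text{for all }N,m\ge1.
\]
In particular, they are Gevrey of order $s\ge1$ if and only if this holds with $B^{N+1}N!^{2s-1}m^{-N}$ on the right.
\end{cor}

For real analytic metrics we prove a local statement.

\begin{theorem}\label{thm:analytic}
Let the metrics be smooth and let $x\in M$. The following are equivalent.
\begin{enumerate}
\item $h_L$ and $h_E$ are real analytic near $x$.
\item For some $B$, we have $|R_N(m)|\le B^{N+1}N!\,m^{-N}$ for all $N,m\ge1$ on a fixed neighborhood of $x$.
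\end{enumerate}
In this case there is $\eps>0$ such that $\|R_{[\eps m]}(m)\|_{\mathcal C^\mu}=O(e^{-\eps m})$ near $x$ for every $\mu$.
\end{theorem}

The implication from (1) to (2) is, for line bundles, the result of~\cite{del,rsv}; our proof of it is short and independent. We know of no earlier proof of the other implication. The same method determines exactly how much regularity a finite expansion requires.

\begin{theorem}\label{thm:holder}
Assume only that $h_L$ is $\mathcal C^2$ with positive curvature and that $h_E$ is continuous. Let $\gamma>0$ be a non-integer. Then $h_L\in\mathcal C^{\gamma+2}$ and $h_E\in\mathcal C^\gamma$ if and only if there are bounded sections $a_0=I,a_1,\dots$ of $\mathrm{End}(E)$ with
\[
\sup_M\Big|m^{-n}\B_m-\sum_{2j<\gamma}a_jm^{-j}\Big|=O(m^{-\gamma/2}).
\]
In particular, a full expansion in $\mathcal C^0$ exists only if both metrics are smooth.
\end{theorem}

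Zelditch proposed a different characterization of analyticity. His conjecture, as recorded by Christ~\cite{christ2}, says that $\B_m(x,y)$ decays exponentially in $m$ away from the diagonal only if $h_L$ is real analytic. Christ proved it for weights on $\C^n$ that depend only on $\Re z$. In general it fails, even if we assume the Gaussian bound that analytic metrics satisfy~\cite{hx1}.

\begin{theorem}\label{thm:zelditch}
Every ample line bundle $L\to M$ has a smooth positive metric which is not real analytic and for which, with $E$ trivial and some $c,C>0$,
\[
|\B_m(x,y)|\le Cm^ne^{-cm\,d(x,y)^2}\qquad\text{for all }x,y\in M,\ m\ge1.
\]
\end{theorem}

\begin{rem}
Theorem 1.3 and Corollary 1.1 of~\cite{liulu} also assert that $\sum a_jm^{-j}$ converges for analytic metrics. It was pointed out in~\cite{hlx} that the proof has errors and that the assertion is doubtful, but no counterexample was given there. Proposition~\ref{prop:example} provides one on $\C\mathbb P^1$.
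\end{rem}

\begin{rem}
Our inverse theorems use the remainders. We do not know whether the bounds $\sup_M|a_j|\le B^{j+1}j!$ alone force a smooth metric to be real analytic.
\end{rem}

The direct estimate starts from the reproducing formula and the integration by parts of Berman, Berndtsson and Sj\"ostrand~\cite{bbs}. We arrange the recursion so that each step costs one Cauchy estimate, which gives $j!$ at once. Replacing the metric by a Taylor polynomial on a shrinking ball is a device used in~\cite{christ1,hx1}. The inverse estimate is modeled on Bernstein's inverse theorems in approximation theory. The function $s\mapsto\sum_ja_j(z)(\phi(z)-s)^{j+1}/(j+1)!$ is a Borel transform of the expansion, akin to the logarithmic term of the Szeg\H o kernel~\cite{bs,lt}, and it has a simple zero at $s=\phi(z)$. We approximate it, up to the factor $H^{-1}$, by linear combinations of Bergman kernels. These extend holomorphically off the diagonal, and so does their zero.

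In \S\ref{sec:prelim} we fix notation and introduce analytic models. In \S\ref{sec:abstract} we prove an abstract inverse theorem. In \S\ref{sec:peak} we construct peak sections and prove Theorem~\ref{thm:direct}. In \S\ref{sec:recover} we verify the assumptions of the abstract theorem and deduce the inverse results. The two examples are in \S\ref{sec:examples}, and the Appendix constructs the models.

\section{Preliminaries}\label{sec:prelim}

The letters $c,C$ denote positive uniform constants that may change at each occurrence. Many statements involve an order $\gamma>0$. The constants do not depend on $\gamma$ when $\gamma\ge1$, and otherwise they depend on a positive lower bound for it. Unless more is stated, $h_L$ is $\mathcal C^2$ and $h_E$ is continuous.

Put $D_r=\{z\in\C^n:|z|<r\}$ and $\D_r=D_r\times D_r$. Points of $\D_r$ are written $\zeta=(z,\tilde z)$, with $|\zeta|=\max(|z|,|\tilde z|)$. Given a point $x$ of a chart, we translate the coordinates so that $x=0$. We also multiply the frame of $L$ by the exponential of an affine function so that $\phi(0)=0$ and $d\phi(0)=0$. We call this the \emph{centered chart} at $x$. In it, $|\phi|\le C|z|^2$ on $D_1$.

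We normalize the inner product by $(f,u)=m^n\int_M\langle f,u\rangle\,dV$, and write sections locally as column vectors. If $\{f_\nu\}$ is an orthonormal basis of $H^0(M,L^m\otimes E)$, then
\[
K_m(z,\tilde z)=\sum_\nu f_\nu(z)f_\nu(\overline{\tilde z})^*
\]
is holomorphic, and
\begin{equation}\label{eq:BK}
m^{-n}\B_m(z)=K_m(z,\bar z)H(z)e^{-m\phi(z)}.
\end{equation}
By the sub-mean value inequality, the pointwise norm of a holomorphic section is at most $C$ times its $L^2$ norm on a surrounding polydisc of radius $cm^{-1/2}$. Hence $|\B_m(x,y)|\le Cm^n$ for all $x,y$, and in a centered chart
\begin{equation}\label{eq:trivial}
|K_m(\zeta)|\le Ce^{Cm|\zeta|^2}\qquad(\zeta\in\D_1).
\end{equation}

Let $\Pi_m$ be the orthogonal projection onto holomorphic sections. The H\"ormander--Demailly estimate~\cite{dem} gives a uniform $m_0$ such that, for smooth sections $u$,
\begin{equation}\label{eq:hormander}
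\|u-\Pi_mu\|\le Cm^{-1/2}\|\bar\pa u\|\qquad(m\ge m_0).
\end{equation}
This needs no further regularity of the metrics. Indeed, replacing $\omega$ and $h_E$ by fixed smooth metrics changes the norms by uniform factors, and $h_L$ can be approximated in $\mathcal C^2$ by smooth metrics.

\begin{lemma}\label{lem:two}
Let $u$ be holomorphic on $\D_r$. If $|u|\le X$ on $\D_r$ and $|u(z,\bar z)|\le Y$ for $z\in D_r$, then $|u|\le\sqrt{XY}$ on $\D_{r/4}$.
\end{lemma}

\begin{proof}
We may assume $Y\le X$. Write a point of $\D_{r/4}$ as $(a+ib,\bar a+i\bar b)$ with $|a|,|b|<r/4$. The function $w\mapsto u(a+wb,\bar a+w\bar b)$ is holomorphic for $|w|\le3$ and is bounded by $Y$ for real $w$. In the upper half disc, the harmonic measure of the diameter at $w=i$ is $1-\frac4\pi\arctan\frac13>\frac12$. The two-constants theorem gives the result.
\end{proof}

\begin{definition}\label{def:model}
Let $\gamma>0$ and $0<\rho\le1$. In a centered chart at $x$, a \emph{model of order $\gamma$ and radius $\rho$} is a pair of holomorphic functions $(\Psi,\cH)$ on $\D_\rho$ with the following properties. We have $|\Psi|\le A\rho^2$ and $|\cH|\le A$, the function $\psi(z)=\Psi(z,\bar z)$ is real, and for $z\in D_\rho$ and $j=0,1,2$,
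\[
|\nabla^j(\phi-\psi)(z)|\le A|z|^{2-j}(|z|/\rho)^\gamma,\qquad |H(z)-\cH(z,\bar z)|\le A(|z|/\rho)^\gamma.
\]
\end{definition}

Here $A$ is a fixed uniform constant, large enough for the next lemma, which is proved in the Appendix. Note that $\psi$ and $\phi$ have the same $2$-jet at $0$. So $|\Psi(\zeta)|\le A|\zeta|^2$ by the Schwarz lemma. For a non-integer $\gamma$ put
\[
Y_\gamma=1+\max_U\big(\|\phi\|_{\mathcal C^{\gamma+2}(U)}+\|H\|_{\mathcal C^\gamma(U)}\big).
\]

\begin{lemma}\label{lem:model}
Let $x$ be a point of a chart.
\begin{enumerate}
\item If the metrics are smooth and $k\ge1$, there is a model at $x$ of order $k$ and radius $c\rho_k$ having the same $k$-jet as $(\phi,H)$.
\item If $Y_\gamma<\infty$, there is a model at $x$ of order $\gamma$ and radius $c_\gamma Y_\gamma^{-1/\gamma}$. The constant $c_\gamma$ is locally bounded below for non-integer $\gamma$.
\item If the metrics are real analytic near $x$, their holomorphic extensions are models of every order, with one fixed radius, at all points near $x$.
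\end{enumerate}
\end{lemma}

\section{An abstract inverse theorem}\label{sec:abstract}

This section uses no geometry. We begin with a discrete substitute for the inverse Laplace transform.

\begin{lemma}\label{lem:coeff}
For each $J\ge1$ there are real numbers $c_{J,\ell}$, $J\le\ell\le3J+1$, such that $\sum_\ell|c_{J,\ell}|\le C^J$ and
\begin{equation}\label{eq:moments}
\sum_\ell c_{J,\ell}\,\ell^{\,i}=\delta_{i1}\qquad(-J\le i\le J+1).
\end{equation}
Moreover, for $0\le j<J$ and complex $|\xi|\le1$,
\begin{equation}\label{eq:borel}
\Big|\sum_\ell c_{J,\ell}\,\ell^{-j}e^{\ell\xi}-\frac{\xi^{j+1}}{(j+1)!}\Big|\le C^JJ^{-j}|\xi|^{J+2}.
\end{equation}
\end{lemma}

\begin{proof}
Let $L_\ell(X)$ be the Lagrange basis for the $2J+2$ nodes $J,\dots,3J+1$. Let $c_{J,\ell}$ be $\ell^J$ times the coefficient of $X^{J+1}$ in $L_\ell$. Interpolating $X^{i+J}$ gives~\eqref{eq:moments}. On the circle $|X|=J$,
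\[
|L_\ell(X)|\le\frac{(5J)^{2J+1}}{(\ell-J)!\,(3J+1-\ell)!}\le\frac{(10J)^{2J+1}}{(2J+1)!}\le C^J.
\]
Cauchy's inequality gives $|c_{J,\ell}|\le(4J)^JJ^{-J-1}C^J$, which proves the first bound. For~\eqref{eq:borel}, expand $e^{\ell\xi}$ in powers of $\xi$. By~\eqref{eq:moments}, the terms of degree at most $J+1$ add up to $\xi^{j+1}/(j+1)!$. The others contribute at most $\sum_\ell|c_{J,\ell}|\ell^{-j}e^\ell|\xi|^{J+2}$.
\end{proof}

\begin{theorem}\label{thm:abstract}
Let $\gamma>0$, $N=\lceil\gamma/2\rceil$ and $\eps>0$. Let $\kappa_1,\kappa_2,\dots$ be holomorphic square-matrix functions on $\D_1$. Let $t$ be a real function and $p_0,\dots,p_{N-1}$ matrix functions on $D_1$. Assume that
\begin{enumerate}
\item $|\kappa_\ell|\le C_0^\ell$ on $\D_1$;
\item $|t(z)|\le C_0|z|^2$, and $p_0$ is Hermitian with $C_0^{-1}I\le p_0\le C_0I$;
\item for $\nu=\gamma$ and for every even integer $0<\nu<\gamma$,
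\[
\Big|e^{-\ell t(z)}\kappa_\ell(z,\bar z)-\sum_{2j<\nu}p_j(z)\ell^{-j}\Big|\le C_0\Big(\frac{\eps^2\nu}{\ell}\Big)^{\nu/2}\qquad(z\in D_1,\ \ell\ge1).
\]
\end{enumerate}
There are positive $\eps_0,\delta,C$, depending only on $C_0$, the dimensions and a lower bound for $\min(\gamma,1)$, such that the following holds. If $\eps\le\eps_0$, there are a holomorphic function $T$ and a holomorphic matrix $P$ on $\D_\delta$ with $|T|+|P|+|P^{-1}|\le C$ and
\begin{equation}\label{eq:abs-real}
|T(z,\bar z)-t(z)|+|P(z,\bar z)-p_0(z)|\le C(C\eps)^\gamma\qquad(z\in D_\delta).
\end{equation}
Furthermore, suppose that at some $\zeta\in\D_\delta$ there are $t'\in\C$ with $|t'|\le C_0|\zeta|^2$, and matrices $p_0',\dots,p_{N-1}'$, such that
\begin{equation}\label{eq:abs-hyp}
\Big|\kappa_\ell(\zeta)-e^{\ell t'}\sum_{j<N}p_j'\ell^{-j}\Big|\le\eta\qquad(N\le\ell\le3N+1).
\end{equation}
Then
\begin{equation}\label{eq:abs-complex}
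|T(\zeta)-t'|+|P(\zeta)-p_0'|\le C^N\eta.
\end{equation}
\end{theorem}

\begin{proof}
For $1\le J\le N$ define
\[
F_J(\zeta,s)=\sum_{\ell=J}^{3J+1}c_{J,\ell}\,e^{-\ell s}\kappa_\ell(\zeta).
\]
This function is holomorphic, and $|F_J|\le C^J$ for $\zeta\in\D_1$ and $|s|\le1$. We first show that $F_N$ is bounded independently of $N$ on a smaller set.

Letting $\ell\to\infty$ in (3) gives $|p_j|\le C_0(2j\eps^2)^j$ for $1\le j<N$. Hence $\sum_{j<J}|p_j|J^{-j}\le C$ if $\eps\le1/2$. Let $|z|,|s|<\delta_1$ with $\delta_1$ small, and put $\xi=t(z)-s$, so that $|\xi|\le2\delta_1$. Use (3) with $\nu=\min(2J,\gamma)$ and note that $\nu/\ell\le2$ for $\ell\ge J$. Together with~\eqref{eq:borel}, this gives
\[
\Big|F_J(z,\bar z,s)-\sum_{j<J}p_j(z)\frac{\xi^{j+1}}{(j+1)!}\Big|\le C^J\big(\delta_1^J+\eps^{\min(2J,\gamma)}\big).
\]
Also $|p_J||\xi|^{J+1}/(J+1)!\le C^J\delta_1^J$ for $J<N$. Therefore
\[
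|(F_{J+1}-F_J)(z,\bar z,s)|\le C^J(\delta_1^J+\eps^{2J})\qquad(J<N),
\]
where $C$ does not depend on $\delta_1$ or $\eps$. Apply Lemma~\ref{lem:two} for each $s$. If $\delta_1$ and $\eps_0$ are small, we get $|F_{J+1}-F_J|\le2^{-J}$ on $\D_{\delta_1/4}\times\{|s|<\delta_1\}$. Summing over $J$, we find that $|F_N|\le C$ on this set.

Next, if~\eqref{eq:abs-hyp} holds with $|t'|\le1$, then~\eqref{eq:moments} gives
\begin{equation}\label{eq:exact}
|F_N(\zeta,t')|+|\pa_sF_N(\zeta,t')+p_0'|\le C^N\eta.
\end{equation}
By (3), this applies at $\zeta=(z,\bar z)$, $|z|<\delta_1$, with $t'=t(z)$, $p_j'=p_j(z)$ and $\eta=C^N\eps^\gamma$. In that case $C^N\eta\le C(C\eps)^\gamma$. In particular, when $\eps_0$ is small, $F_N(0,0)$ is close to $0$ and $\pa_sF_N(0,0)$ is close to $-p_0(0)$.

Let $f=\operatorname{tr}F_N$. Since $F_N$ is bounded, Cauchy's inequalities give $\delta_2,c_1>0$ such that, on $\D_{\delta_2}\times\{|s|\le\delta_2\}$,
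\[
\Re\pa_sf\le-c_1,\qquad|\pa_sF_N|+|(\pa_sF_N)^{-1}|+|\pa_s^2F_N|\le C.
\]
Thus $|f(\zeta,s)-f(\zeta,s')|\ge c_1|s-s'|$ there. Choose $\delta<\delta_2$, and decrease $\eps_0$, so that $C_0\delta^2\le\delta_2$ and $|f(\zeta,0)|<c_1\delta_2$ on $\D_\delta$. By Rouch\'e's theorem, $f(\zeta,\cdot)$ has exactly one zero $T(\zeta)$ in $|s|<\delta_2$. It is simple, so it depends holomorphically on $\zeta\in\D_\delta$. Put $P(\zeta)=-\pa_sF_N(\zeta,T(\zeta))$.

We have $|T(\zeta)-t'|\le|f(\zeta,t')|/c_1$. So~\eqref{eq:abs-complex} follows from~\eqref{eq:exact} and the bound on $\pa_s^2F_N$. Estimate~\eqref{eq:abs-real} is the special case $\zeta=(z,\bar z)$ considered above.
\end{proof}

\section{Peak sections}\label{sec:peak}

We now show that a model at one point determines the Bergman kernel near that point.

\begin{prop}\label{prop:peak}
Let $(\Psi,\cH)$ be a model of order $\gamma$ and radius $\rho$ at $x$. Put
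\[
\eps_m=\Big(\frac{C\gamma}{m\rho^2}\Big)^{\gamma/2}.
\]
There are holomorphic matrices $b_j$ on $\D_{c\rho}$, with $b_0=\cH^{-1}$ and $|b_j|\le C^{j+1}j!\,\rho^{-2j}$, such that for all $m\ge1$,
\begin{align}
\Big|K_m(\zeta)-e^{m\Psi(\zeta)}\sum_{2j<\gamma}b_j(\zeta)m^{-j}\Big|&\le Ce^{Cm|\zeta|^2}\eps_m&&(\zeta\in\D_{c\rho}),\label{eq:near}\\
m^{-n}|\B_m(x,x')|&\le C\big(e^{-cm\,d(x,x')^2}+\eps_m\big)&&(x'\in M).\label{eq:far}
\end{align}
\end{prop}

\begin{proof}
Dilate the coordinates by $\rho$, divide $\phi$ and $\Psi$ by $\rho^2$, and put $\lambda=m\rho^2$. The model now has radius $1$. For $u$ supported in the chart,
\[
(f,u)=\Big(\frac\lambda\pi\Big)^n\int u^*Wf\,e^{-\lambda\phi}\,dV_0,\qquad W=H\det(\phi_{k\bar l}),
\]
where $dV_0$ is Lebesgue measure. Let $\cW=\cH\det(\pa_{z_k}\pa_{\tilde z_l}\Psi)$. Then $|W(w)-\cW(w,\bar w)|\le C|w|^\gamma$ near $0$.

\smallskip\noindent\emph{Step 1: the coefficients.}
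For $(y,w,\tilde w)\in D_\delta\times D_{3\delta}\times D_{4\delta}$ put
\[
S=\Psi(w,\tilde w)-\Psi(y,\tilde w)=\sum_k(w_k-y_k)\theta_k,\qquad
\theta_k=\int_0^1\Psi_{z_k}(y+t(w-y),\tilde w)\,dt,
\]
and let $G_{ki}=\pa\theta_k/\pa\tilde w_i$. We fix a small uniform $\delta$. Then $G$ is close to $(\phi_{k\bar l}(0))$, and both $G$ and $\cW$ have bounded inverses.

Given a holomorphic matrix $v(y,w,\tilde w)$, set
\[
(\sigma v)(y,\tilde w)=v(y,y,\tilde w)\,\cW(y,\tilde w)^{-1}.
\]
The function $v-(\sigma v)\cW(w,\tilde w)$ vanishes at $w=y$. Replacing the $w_k$ by $y_k$ one at a time, we write it as $\sum_k(w_k-y_k)Q_kv$, where the $Q_kv$ are divided differences. Put $X_iv=\sum_k(G^{-1})_{ik}Q_kv$, so that
\begin{equation}\label{eq:division}
v=(\sigma v)\cW+\sum_i\frac{\pa S}{\pa\tilde w_i}X_iv.
\end{equation}
We have $|w_k-y_k|\ge2\delta$ when $|w_k|=3\delta$. So the maximum principle gives, for each fixed $\tilde w$,
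\[
\sup_{y,w}|X_iv|\le C\sup_{y,w}|v|,
\]
with the same domain on both sides. Define
\[
v_0=(\det G)I,\qquad v_{j+1}=\sum_i\frac{\pa}{\pa\tilde w_i}X_iv_j,\qquad b_j=\sigma v_j.
\]
Then $b_0=\cH^{-1}$. To estimate $v_j$, apply Cauchy's inequality $j$ times in $\tilde w$, reducing the radius by $\delta/j$ each time. This gives
\begin{equation}\label{eq:factorial}
|v_j|+|X_iv_j|+|b_j|\le C^{j+1}j!\qquad(\tilde w\in D_{3\delta}).
\end{equation}
In the original coordinates this is the stated bound on $b_j$.

Let $C_1$ be a large uniform constant. If $\lambda\le C_1\gamma$, then~\eqref{eq:near} and~\eqref{eq:far} follow from~\eqref{eq:trivial}, \eqref{eq:factorial} and $|\B_m|\le Cm^n$, once the constant in $\eps_m$ is large. So assume $\lambda>C_1\gamma$, and put $N=\lceil\gamma/2\rceil$. Then $m\ge\lambda\ge\max(1,m_0)$, and
\begin{equation}\label{eq:small}
\sum_{j\le N}C^{j+1}j!\,\lambda^{-j}\le C,\qquad C^{N+1}N!\,\lambda^{-N}+e^{-c\lambda}\le C\eps_m.
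\end{equation}

\smallskip\noindent\emph{Step 2: the reproducing formula.}
From now on $\tilde w=\bar w$. Since $G$ is close to a positive matrix,
\[
\psi(w)+\psi(y)-2\Re\Psi(y,\bar w)=S(y,w,\bar w)-S(y,w,\bar y)\ge c|w-y|^2.
\]
Also $|\phi-\psi|\le A|w|^{2+\gamma}$. Hence, for $\delta$ small,
\begin{equation}\label{eq:gauss}
\Re\Psi(y,\bar w)-\tfrac12\phi(w)+|\phi-\psi|(w)\le C|y|^2-c|w|^2.
\end{equation}
Let $f$ be a global holomorphic section with $\|f\|=1$. By~\eqref{eq:gauss} and the Cauchy--Schwarz inequality, for any function $a\ge0$,
\begin{equation}\label{eq:CS}
\lambda^n\int_{D_{3\delta}}a\,|f|\,e^{\lambda(\Re\Psi(y,\bar w)-\phi+|\phi-\psi|)}\,dV_0\le Ce^{C\lambda|y|^2}\sup_w\big(a\,e^{-c\lambda|w|^2}\big).
\end{equation}
The exponential in the integrand dominates $|e^{-\lambda S}|$.

Take $\chi\in\mathcal C_c^\infty(D_{3\delta})$ with $\chi=1$ on $D_{2\delta}$, and put
\[
I(v)=\Big(\frac\lambda\pi\Big)^n\int\chi\,e^{-\lambda S}\,vf\,dV_0.
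\]
We claim, as in~\cite{bbs}, that
\begin{equation}\label{eq:reproduce}
|f(y)-I(v_0)|\le Ce^{C\lambda|y|^2-c\lambda}.
\end{equation}
For $s\ge0$ let $G^s=G+sI$ and $e_s=\exp(-\lambda S-\lambda s\sum_k|w_k-y_k|^2)$. The integral $I_s=(\lambda/\pi)^n\int\chi e_s(\det G^s)f\,dV_0$ equals $I(v_0)$ at $s=0$ and tends to $f(y)$ as $s\to\infty$. The matrix $G^s$ is a Jacobian matrix in $\bar w$, so its cofactors satisfy $\sum_i\pa_{\bar w_i}\operatorname{cof}(G^s)_{ki}=0$. It follows that
\[
\frac{\pa}{\pa s}\big(e_s\det G^s\big)=\sum_{i,k}\frac{\pa}{\pa\bar w_i}\Big(e_s\,(\bar w_k-\bar y_k)\operatorname{cof}(G^s)_{ki}\Big).
\]
Integrate by parts. On the support of $\bar\pa\chi$ we have $|w|\ge2\delta$ and $|w-y|\ge\delta$, so~\eqref{eq:CS} gives
\[
|dI_s/ds|\le C(1+s)^{n-1}e^{-\lambda s\delta^2}e^{C\lambda|y|^2-c\lambda}.
\]
Integrating in $s$ proves~\eqref{eq:reproduce}.

By~\eqref{eq:division},
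\[
e^{-\lambda S}v_j=e^{-\lambda S}\big(b_j\cW+\lambda^{-1}v_{j+1}\big)-\lambda^{-1}\sum_i\frac{\pa}{\pa\bar w_i}\big(e^{-\lambda S}X_iv_j\big).
\]
Use this for $j=0,\dots,N-1$ and integrate the last term by parts. Put $b=\sum_{j<N}b_j\lambda^{-j}$, which is bounded. Then~\eqref{eq:factorial}, \eqref{eq:small}, \eqref{eq:CS} and~\eqref{eq:reproduce} yield
\begin{equation}\label{eq:model-reproduce}
|f(y)-I(b\cW)|\le Ce^{C\lambda|y|^2}\eps_m.
\end{equation}

\smallskip\noindent\emph{Step 3: comparison with the true kernel.}
For a unit vector $\xi$ define the smooth peak section
\[
u(w)=\chi(w)\big(e^{\lambda\Psi(y,\bar w)}b(y,\bar w)\big)^*\xi.
\]
It is holomorphic on $D_{2\delta}$. The integrals $(f,u)$ and $\xi^*I(b\cW)$ differ only in that the first contains $We^{-\lambda\phi}$ where the second contains $\cW e^{-\lambda\psi}$. We have
\[
|We^{-\lambda\phi}-\cW e^{-\lambda\psi}|\le C(1+\lambda|w|^2)|w|^\gamma e^{\lambda(-\phi+|\phi-\psi|)}
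\]
and $(1+\lambda|w|^2)|w|^\gamma e^{-c\lambda|w|^2}\le C\eps_m$. So~\eqref{eq:CS} and~\eqref{eq:model-reproduce} give
\[
|\xi^*f(y)-(f,u)|\le Ce^{C\lambda|y|^2}\eps_m.
\]

Let $k_y$ be the global holomorphic section given locally by $K_m(y,\bar w)^*\xi$, so that $\xi^*f(y)=(f,k_y)$. Since $f$ is arbitrary, we have bounded $\|k_y-\Pi_mu\|$. By~\eqref{eq:hormander} and~\eqref{eq:gauss},
\[
\|u-\Pi_mu\|\le Cm^{-1/2}\rho^{-1}e^{C\lambda|y|^2-c\lambda},
\]
and $m^{-1/2}\rho^{-1}\le1$. Therefore
\[
\|k_y-u\|\le Ce^{C\lambda|y|^2}\eps_m.
\]
The sub-mean value inequality for $k_y-u$ at points of $D_\delta$ gives~\eqref{eq:near}. For $y=0$, the pointwise norm of $u$ is at most $Ce^{-cm\,d(x,\cdot)^2}$ by~\eqref{eq:gauss}. The sub-mean value inequality for $k_0$ at $x'$ then gives~\eqref{eq:far}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:direct}]
The case $k=0$ is the bound $|\B_m|\le Cm^n$. Let $k\ge1$, and take a model at $x$ of order $k$ and radius $\rho$ with the same $k$-jet as the metrics. By~\eqref{eq:BK}, the holomorphic function $\mathcal F=K_m\cH e^{-m\Psi}$ satisfies $\pa^\alpha\mathcal F(0)=m^{-n}\pa^\alpha\B_m(x)$.

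Put $Q=k/(m\rho^2)$. We use Cauchy's inequalities on the polydisc of radius $c\rho\min(1,\sqrt Q)$, where $m|\zeta|^2\le k$. For $2j<k$ we also have, from the bound on $b_j$ in $\D_{c\rho}$,
\[
|\pa^\alpha(b_j\cH)(0)|\,m^{-j}\le C^{k+1}\alpha!\,\rho^{-|\alpha|}Q^j.
\]
If $Q\le1$, the error in~\eqref{eq:near} contributes at most $C^{k+1}\alpha!\rho^{-|\alpha|}Q^{(k-|\alpha|)/2}$, and $(k-|\alpha|)/2=N$. The terms with $N\le j<k/2$ obey the same bound. If $Q>1$, then $|\mathcal F|\le C^{k+1}$ on the polydisc by~\eqref{eq:trivial}, and $Q^j\le Q^N$ for $j\le N$. In both cases, since $k^N\le e^kN!$,
\begin{equation}\label{eq:pointwise}
\Big|m^{-n}\pa^\alpha\B_m(x)-\sum_{j<N}\pa^\alpha(b_j\cH)(0)\,m^{-j}\Big|\le C^{k+1}\alpha!\,N!\,\rho^{-k}m^{-N}.
\end{equation}
Letting $m\to\infty$ and comparing with Theorem~\ref{thm:CZ}, we see that $\pa^\alpha(b_j\cH)(0)=\pa^\alpha a_j(x)$ for $j<N$. By Lemma~\ref{lem:model}(1) we may take $\rho=c\rho_k$.
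\end{proof}

\section{Recovering the metrics from the remainder}\label{sec:recover}

\begin{definition}
Let $\gamma>0$ and $0<\tau\le1$. The expansion has \emph{order $\gamma$ and radius $\tau$} on a set if there are $a_0=I,a_1,\dots$ such that, on this set,
\[
\Big|m^{-n}\B_m-\sum_{2j<\nu}a_jm^{-j}\Big|\le\Big(\frac{\nu}{m\tau^2}\Big)^{\nu/2}\qquad(m\ge1)
\]
for $\nu=\gamma$ and for every even integer $0<\nu<\gamma$.
\end{definition}

\begin{prop}\label{prop:approx}
Suppose that, in a centered chart at $x$, the expansion has order $\gamma$ and radius $\tau$ on $D_\tau$. There are uniform $\eps_0,\delta>0$ with the following property. Let $r_0^{-2}=\lceil(\eps_0\tau)^{-2}\rceil$ and $r_i=2^{-i}r_0$. Then there are holomorphic $\Psi_i,\cH_i$ on $\D_{\delta r_i}$ with
\begin{gather}
r_i^{-2}|\Psi_i|+|\cH_i|\le C,\label{eq:bounded}\\
r_i^{-2}|\Psi_i(z,\bar z)-\phi(z)|+|\cH_i(z,\bar z)-H(z)|\le C(Cr_i/\tau)^\gamma.\label{eq:real}
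\end{gather}
If $(\Psi,\cH)$ is a model at $x$ of order $\nu\le\gamma$ and radius $\rho$, then for $r_i\le c\rho$,
\begin{equation}\label{eq:complex}
r_i^{-2}|\Psi_i-\Psi|+|\cH_i-\cH|\le C^{\gamma+1}(r_i/\rho)^\nu\quad\text{on }\D_{\delta r_i},
\end{equation}
and for all $i\ge0$,
\begin{equation}\label{eq:step}
r_i^{-2}|\Psi_{i+1}-\Psi_i|+|\cH_{i+1}-\cH_i|\le C^{\gamma+1}(r_i/\rho)^{\nu/2}(r_i/\tau)^{\gamma/2}\quad\text{on }\D_{\delta r_i/8}.
\end{equation}
Estimate~\eqref{eq:step} also holds with $\nu=0$, without any model.
\end{prop}

\begin{proof}
Write $r=r_i$. Then $q=r^{-2}$ is an integer. Put
\[
\kappa_\ell(\zeta)=K_{q\ell}(r\zeta),\quad t(z)=q\phi(rz),\quad p_j(z)=q^{-j}(a_jH^{-1})(rz),\quad\eps=r/\tau.
\]
Assumption (1) of Theorem~\ref{thm:abstract} follows from~\eqref{eq:trivial}, (2) from the choice of chart, and (3) from~\eqref{eq:BK}. The constant $C_0$ is uniform, and we take $C_0\ge A$. Set
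\[
\Psi_i(\zeta)=r^2T(\zeta/r),\qquad\cH_i(\zeta)=P(\zeta/r)^{-1}.
\]
This gives~\eqref{eq:bounded} and~\eqref{eq:real}.

Given a model and $r\le c\rho$, we apply~\eqref{eq:near} with $m=q\ell$, where $N\le\ell\le3N+1$ and $N=\lceil\gamma/2\rceil$. It shows that~\eqref{eq:abs-hyp} holds at every $\zeta\in\D_\delta$. Here $t'=q\Psi(r\zeta)$, we have $p_j'=q^{-j}b_j(r\zeta)$ for $2j<\nu$ and $p_j'=0$ otherwise, and $\eta=C^{\gamma+1}(r/\rho)^\nu$. Since $b_0=\cH^{-1}$, estimate~\eqref{eq:abs-complex} gives~\eqref{eq:complex}.

On $\D_{\delta r_i/2}$, the left side of~\eqref{eq:step} is at most $C^{\gamma+1}(r_i/\rho)^\nu$. This follows from~\eqref{eq:complex} if $r_i\le c\rho$, and from~\eqref{eq:bounded} if $r_i>c\rho$ or $\nu=0$. At the points $(z,\bar z)$ it is at most $C(Cr_i/\tau)^\gamma$, by~\eqref{eq:real}. Lemma~\ref{lem:two} now gives~\eqref{eq:step}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
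The first inequality follows from Theorem~\ref{thm:direct}, because $\rho_k$ is nonincreasing. For the second, put $\tau=\tau_N$ and $\rho=\rho_{2N-1}$. Fix $1\le k\le2N-1$ and let $\gamma$ be the least even integer greater than $k$. Then $\gamma\le2N$, so the expansion has order $\gamma$ and radius $\tau$ on $M$. We apply Proposition~\ref{prop:approx} at an arbitrary point of a chart.

Let $|\alpha|=k+2$ and $|\beta|=k$. The metrics are smooth, so they have a model of order $\gamma$ with some positive radius. Since $\gamma>k$, estimate~\eqref{eq:complex} for this model shows that
\[
\pa^\alpha\Psi_i(0)\to\pa^\alpha\phi(0),\qquad\pa^\beta\cH_i(0)\to\pa^\beta H(0)\qquad(i\to\infty).
\]
Next use~\eqref{eq:step} with the model of order $k$ and radius $c\rho_k\ge c\rho$. Together with~\eqref{eq:bounded} for $i=0$ and Cauchy's inequalities, it gives
\begin{align*}
\frac{|\pa^\alpha\phi(0)|}{\alpha!}+\frac{|\pa^\beta H(0)|}{\beta!}
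&\le C^kr_0^{-k}+C^k\sum_{i\ge0}r_i^{-k}(r_i/\rho)^{k/2}(r_i/\tau)^{\gamma/2}\\
&\le C^k\big(\tau^{-k}+(\rho\tau)^{-k/2}\big).
\end{align*}
In the last step we used $\gamma-k\ge1$ and $c\tau\le r_0\le\tau$. This holds at every point and for every $k\le2N-1$. By the definition of $\rho_{2N-1}$,
\[
\rho^{-1}\le C\big(\tau^{-1}+(\rho\tau)^{-1/2}\big).
\]
Thus $\tau/\rho\le C(1+\sqrt{\tau/\rho})$, and so $\tau\le C\rho$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:DC}]
The assumptions on $\cM$ give $\cM_k\le\cM_{k+2}\le B^k\cM_k$ for $k\ge1$ and some $B$. Hence the metrics are of class $\cM$ if and only if $\rho_k^{-1}=O(\cM_k^{1/k})$. Likewise, the remainder bound holds if and only if $\tau_N^{-1}=O(\cM_{2N}^{1/2N})$. These two conditions are equivalent by Theorem~\ref{thm:main}, where for the converse we take $N=[k/2]+1$. The Gevrey case is $\cM_k=k!^{s-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
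Assume (1). By Lemma~\ref{lem:model}(3), estimate~\eqref{eq:pointwise} holds near $x$ for all $k$, with a fixed $\rho$. This gives (2), and the choice $N=[\eps m]$ with $\eps$ small gives the last assertion.

Assume (2). For some $\tau>0$, the expansion has every even order $\gamma$, with radius $\tau$, on $D_\tau$. Fix $i$ so that $Cr_i/\tau\le1/2$ in~\eqref{eq:real}, and let $\gamma\to\infty$. By~\eqref{eq:bounded} and Montel's theorem, a subsequence of the pairs $(\Psi_i,\cH_i)$ converges on the fixed polydisc $\D_{\delta r_i}$. By~\eqref{eq:real}, the limit is a holomorphic extension of $(\phi,H)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:holder}]
If $Y_\gamma<\infty$, the expansion follows from Lemma~\ref{lem:model}(2) and~\eqref{eq:near} at $\zeta=0$, with $a_j(x)=b_j(0)H(0)$.

Conversely, the hypothesis implies that the expansion has order $\gamma$ and some radius $\tau$ on $M$. From now on the constants may depend on $\gamma$ and $\tau$. We use Campanato's characterization of H\"older spaces~\cite{camp} in the following form. Let $\beta>0$ be a non-integer, and let $|f|\le X$ on a chart $U$. Suppose that for each $x\in U$ there is a polynomial $P_x$ of degree at most $[\beta]$ with $|f(z)-P_x(z)|\le X|z-x|^\beta$ for $|z-x|\le c$. Then $\|f\|_{\mathcal C^\beta(U)}\le C_\beta X$, with $C_\beta$ locally bounded in $\beta\notin\mathbb Z$.

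Let $\beta\le\gamma$ be a non-integer. Suppose that the left side of~\eqref{eq:step} is at most $Xr_i^\beta$ for all $i$, at every point of every chart. We claim that
\begin{equation}\label{eq:campanato}
Y_\beta\le C_\beta(1+X).
\end{equation}
By Cauchy's inequalities, the Taylor coefficients of $\Psi_i$ of degree $l<\beta+2$ converge as $i\to\infty$, with error at most $C_\beta Xr_i^{\beta+2-l}$. Let $P_x$ be the limiting polynomial. Summing the differences from $0$ to $i$, we see that the derivatives of $\Psi_i$ of order $[\beta]+3$ are at most $C_\beta(1+X)r_i^{\beta-[\beta]-1}$ on $\D_{\delta r_i/16}$. Hence $|\Psi_i-P_x|\le C_\beta(1+X)r_i^{\beta+2}$ there. Taking $r_i$ comparable to $|z|$ and using~\eqref{eq:real}, we get
\[
|\phi(z)-P_x(z,\bar z)|\le C_\beta(1+X)|z|^{\beta+2}\qquad(|z|\le c).
\]
The same argument applies to $H$, with exponent $\beta$. This proves~\eqref{eq:campanato}.

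By~\eqref{eq:step} with $\nu=0$, we have $Y_\beta<\infty$ for non-integer $\beta\le\gamma/2$. If $Y_\nu<\infty$ for a non-integer $\nu<\gamma$, then Lemma~\ref{lem:model}(2) and~\eqref{eq:step} give $Y_\beta<\infty$ for non-integer $\beta\le(\nu+\gamma)/2$. By iteration, $Y_\nu<\infty$ for every non-integer $\nu<\gamma$.

Finally, let $\nu<\gamma$ be close to $\gamma$, and take $\beta=\nu$ and $\rho=c_\nu Y_\nu^{-1/\nu}$. By~\eqref{eq:step} we may take $X=CY_\nu^{1/2}$. Then~\eqref{eq:campanato} reads $Y_\nu\le C(1+Y_\nu^{1/2})$, with $C$ independent of $\nu$. So $Y_\nu$ stays bounded as $\nu\uparrow\gamma$, and $Y_\gamma<\infty$.
\end{proof}

\section{On a conjecture of Zelditch, and a divergent expansion}\label{sec:examples}

Estimate~\eqref{eq:far} needs a model at only one of the two points. For this reason off-diagonal decay can miss an isolated singularity.

\begin{proof}[Proof of Theorem~\ref{thm:zelditch}]
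Embed $M$ in a projective space by a power of $L$, so that a chosen point $p$ goes to $[1:0:\dots:0]$. Let $h_0$ be the positive real analytic metric on $L$ induced by the Fubini--Study metric. The function
\[
u=\sum_{j\ge1}|Z_j|^2\Big/\sum_{j\ge0}|Z_j|^2
\]
is real analytic on $M$ and comparable to $d(\cdot,p)^2$. For small $a>0$ the metric
\[
h_L=h_0\exp\big(-a\,e^{-1/u}\big)
\]
is smooth and positive. It is not analytic at $p$, because $e^{-1/u}$ is flat there without vanishing identically. In this proof the constants may depend on $h_L$.

Let $x\ne p$ and $d=d(x,p)$. Then $u(x)\ge cd^2$ and $|\nabla u(x)|\le Cd$. So on a polydisc $\D_\rho$ with $\rho=cd$, the holomorphic extension of $u$ differs from $u(x)$ by at most $u(x)/2$. There $\Re(1/u)\ge c/d^2$, and hence $|e^{-1/u}|\le C\rho^2$. By Cauchy's inequalities, the same bound holds after the affine Taylor part is subtracted. Therefore, after enlarging $A$, the holomorphic extension of $\phi$ together with $\cH=1$ is a model at $x$ of radius $\rho$ and of every order.

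In~\eqref{eq:far} take $\gamma=m\rho^2/(e^2C)$, where $C$ is the constant in $\eps_m$, so that $\eps_m=e^{-\gamma}$. If this $\gamma$ is less than $1$, use $|\B_m|\le Cm^n$ instead. We obtain
\[
|\B_m(x,y)|\le Cm^n\big(e^{-cm\,d(x,y)^2}+e^{-cm\,d(x,p)^2}\big).
\]
Since $|\B_m(x,y)|$ is symmetric, we may assume $d(x,p)\ge d(y,p)$. Then $d(x,p)\ge d(x,y)/2$, and the theorem follows.
\end{proof}

We end by showing that, for analytic metrics, the factor $N!$ is already present in the coefficients.

\begin{prop}\label{prop:example}
Let $M=\C\mathbb P^1$ and $L=\mathcal O(2)$, let $E$ be trivial, and let $\phi=\log(1+|z|^2+|z|^4)$. This metric is positive and real analytic, and
\[
\limsup_{j\to\infty}\big(|a_j(0)|/j!\big)^{1/j}=\frac1{\log(4/3)}.
\]
In particular, $\sum a_j(0)m^{-j}$ diverges for every $m$.
\end{prop}

\begin{proof}
The metric is pulled back from the Fubini--Study metric by the embedding $[1:z:z^2]$. Put $u=|z|^2$ and $t=\log(1+u+u^2)$, and let
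\[
g(t)=u\,\frac{dt}{du}=2-\tfrac12e^{-t}\big(3+\sqrt{4e^t-3}\big).
\]
The monomials are orthogonal and only the constant one is nonzero at the origin. By Watson's lemma,
\[
\frac{m}{\B_m(0)}=m\int_0^\infty e^{-mt}g'(t)\,dt\sim\sum_{j\ge0}g^{(j+1)}(0)\,m^{-j}.
\]
We have $g'(0)=1$, and the Taylor series of $g'$ at $0$ has radius of convergence $\log(4/3)$.

It remains to see that $\limsup(|c_j|/j!)^{1/j}$ is the same for a formal series $\sum c_jm^{-j}$ with $c_0=1$ and for its reciprocal. For $B>0$ use the norm $\sum|c_j|/(B^jj!)$. For positive integers $j_1,\dots,j_k$ we have $k!\,j_1!\cdots j_k!\le(j_1+\dots+j_k)!$. So a series $f$ without constant term satisfies $\|f^k\|\le\|f\|^k/k!$. Hence $(1-f)^{-1}$ has finite norm whenever $f$ has, which proves the assertion.
\end{proof}

\appendix

\section{Analytic models}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
First suppose that $x$ lies in the part $\{|z|<1/2\}$ of its chart.

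For (1), let $\Psi$ and $\cH$ be the Taylor polynomials of $\phi$ and $H$ of degrees $k+2$ and $k$, with $\bar z$ replaced by $\tilde z$. There are at most $C^j$ multi-indices of length $j$. By the definition of $\rho_k$, we get $|\Psi(\zeta)|\le C|\zeta|^2$ and $|\cH|\le C$ on $\D_{c\rho_k}$. For $|z|<c\rho_k$ and $j\le2$, Taylor's formula gives
\[
|\nabla^j(\phi-\psi)|\le C^k\rho_k^{-k}|z|^{k+2-j},\qquad|H(z)-\cH(z,\bar z)|\le C^k\rho_k^{-k}|z|^k.
\]
The factor $C^k$ is absorbed by decreasing $c$.

For (2), the interpolation inequalities for H\"older norms give
\[
\|\phi\|_{\mathcal C^{j+2}(U)}+\|H\|_{\mathcal C^j(U)}\le C_\gamma Y_\gamma^{j/\gamma}\qquad(0\le j<\gamma).
\]
The same argument then applies to the Taylor polynomials of degrees $[\gamma]+2$ and $[\gamma]$.

A general point $x$ of a chart lies in the part $\{|z|<1/2\}$ of some chart, where we have just built a model. The two centered charts are related by
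\[
\phi\mapsto\phi\circ\Phi+g+\bar g,\qquad H\mapsto V^*(H\circ\Phi)V.
\]
Here $\Phi,g,V$ are holomorphic and uniformly bounded on a polydisc of uniform radius, with $\Phi(0)=0$ and $g=O(|z|^2)$. Apply the same substitution to $(\Psi,\cH)$, writing $\tilde z$ for $\bar z$ in the antiholomorphic factors. This preserves the agreement of jets. It also preserves the inequalities of Definition~\ref{def:model}, after the radius and the constant are multiplied by uniform factors. We fix $A$ accordingly.

In (3), the errors in Definition~\ref{def:model} vanish. At all points near $x$ we have $|\Psi|\le C\rho^2+O(\rho^3)$ and $|\cH|\le C+O(\rho)$ on $\D_\rho$. So any sufficiently small fixed $\rho$ will do.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bbs} R. Berman, B. Berndtsson and J. Sj\"ostrand, \emph{A direct approach to Bergman kernel asymptotics for positive line bundles}, Ark. Mat. \textbf{46} (2008), 197--217.

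\bibitem{bd} Z. B{\l}ocki and T. Darvas, \emph{Sharp $C^{1,\bar1}$ estimates in K\"ahler quantization and non-pluripolar Radon measures}, arXiv:2602.03111.

\bibitem{bs} L. Boutet de Monvel and J. Sj\"ostrand, \emph{Sur la singularit\'e des noyaux de Bergman et de Szeg\H o}, Ast\'erisque \textbf{34--35} (1976), 123--164.

\bibitem{camp} S. Campanato, \emph{Propriet\`a di una famiglia di spazi funzionali}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{18} (1964), 137--160.

\bibitem{cat} D. Catlin, \emph{The Bergman kernel and a theorem of Tian}, Analysis and geometry in several complex variables, Birkh\"auser, 1999, 1--23.

\bibitem{charles} L. Charles, \emph{Analytic Berezin--Toeplitz operators}, Math. Z. \textbf{299} (2021), 1015--1035.

\bibitem{christ1} M. Christ, \emph{Upper bounds for Bergman kernels associated to positive line bundles with smooth Hermitian metrics}, arXiv:1308.0062.

\bibitem{christ2} M. Christ, \emph{Off-diagonal decay of Bergman kernels: on a conjecture of Zelditch}, arXiv:1308.5644.

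\bibitem{dlm} X. Dai, K. Liu and X. Ma, \emph{On the asymptotic expansion of Bergman kernel}, J. Differential Geom. \textbf{72} (2006), 1--41.

\bibitem{del} A. Deleporte, \emph{Toeplitz operators with analytic symbols}, J. Geom. Anal. \textbf{31} (2021), 3915--3967.

\bibitem{dhs} A. Deleporte, M. Hitrik and J. Sj\"ostrand, \emph{A direct approach to the analytic Bergman projection}, Ann. Fac. Sci. Toulouse Math. \textbf{33} (2024), 153--176.

\bibitem{dem} J.-P. Demailly, \emph{Estimations $L^2$ pour l'op\'erateur $\bar\pa$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete}, Ann. Sci. \'Ecole Norm. Sup. \textbf{15} (1982), 457--511.

\bibitem{hlx} H. Hezari, Z. Lu and H. Xu, \emph{Off-diagonal asymptotic properties of Bergman kernels associated to analytic K\"ahler potentials}, arXiv:1705.09281.

\bibitem{hx1} H. Hezari and H. Xu, \emph{Quantitative upper bounds for Bergman kernels associated to smooth K\"ahler potentials}, arXiv:1807.00204.

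\bibitem{hx2} H. Hezari and H. Xu, \emph{On a property of Bergman kernels when the K\"ahler potential is analytic}, arXiv:1912.11478.

\bibitem{liulu} C.-J. Liu and Z. Lu, \emph{Abstract Bergman kernel expansion and its applications}, Trans. Amer. Math. Soc. \textbf{368} (2016), 1467--1495.

\bibitem{lu} Z. Lu, \emph{On the lower order terms of the asymptotic expansion of Tian--Yau--Zelditch}, Amer. J. Math. \textbf{122} (2000), 235--273.

\bibitem{lt} Z. Lu and G. Tian, \emph{The log term of the Szeg\H o kernel}, Duke Math. J. \textbf{125} (2004), 351--387.

\bibitem{rsv} O. Rouby, J. Sj\"ostrand and S. V\~u Ng\d{o}c, \emph{Analytic Bergman operators in the semiclassical limit}, Duke Math. J. \textbf{169} (2020), 3033--3097.

\bibitem{tian} G. Tian, \emph{On a set of polarized K\"ahler metrics on algebraic manifolds}, J. Differential Geom. \textbf{32} (1990), 99--130.

\bibitem{xx} H. Xiong and H. Xu, \emph{Semiclassical asymptotics for Bergman projections with Gevrey weights}, arXiv:2403.14157.

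\bibitem{xu} H. Xu, \emph{Asymptotic properties of Bergman kernels for potentials with Gevrey regularity}, arXiv:1808.02769.

\bibitem{zel} S. Zelditch, \emph{Szeg\H o kernels and a theorem of Tian}, Internat. Math. Res. Notices (1998), no. 6, 317--331.

\bibitem{zhou} S. Zhou, \emph{On the convergence rate of Bergman metrics}, arXiv:2112.08883.

\end{thebibliography}

\end{document}
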